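\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\bff}{\mathfrak{b}}
\newcommand{\cf}{\mathfrak{c}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\qf}{\mathfrak{q}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Nc}{\mathcal{N}}
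\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\dia}[1]{\langle #1\rangle}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GSp}{GSp}

\begin{document}
\title{A Torsion Jacquet--Langlands Transfer in Weight One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B$ be a totally indefinite quaternion algebra over a totally real field $F\neq\Q$, and let $p$ be a prime unramified in $F$ and in $B$. We prove that the Hecke algebra of the weight one interior coherent cohomology modulo $p^m$ of the Shimura variety of $B$, in any degree, is a quotient of a Hecke algebra of Katz Hilbert modular forms of weight one and level prime to $p$. Nothing is assumed about residual Galois representations. The proof combines a recursion for special cycles on a Hilbert--Siegel variety with a difference equation for a partial Frobenius.
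\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
In 1972, Shimizu proved the Jacquet--Langlands transfer by means of theta series \cite{Shi72}. In classical language, he showed that if $T_\af$ are the Hecke operators on a space of automorphic forms for a quaternion algebra, then
\begin{equation}\label{eq:gen}
\sum_{\af} T_\af\, q^\af
\end{equation}
is a Hilbert modular form of the same weight. The argument is analytic and does not see torsion. Calegari and Venkatesh have given evidence that torsion classes obey the transfer as well \cite{CV19}. This paper is about the torsion in coherent cohomology in weight one.

\subsection{A Problem about Torsion Classes}
Let $F$ be a totally real field of degree $d\ge2$, and $p$ a prime unramified in $F$. The prime $p=2$ is allowed. Let $B$ be a quaternion algebra over $F$ that is split at all infinite places and at all primes above $p$. Let $X$ be the smooth model over $\Z_p$ of its Shimura variety, of a sufficiently small level $K$ that is maximal at $p$. Let $\omega$ be the line bundle of parallel weight one on $X$, and $S$ a finite set of primes, none above $p$, outside which $B$ is split and $K$ is maximal.

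If $B$ is a division algebra, then $X$ is projective, and we put $H^i_!=H^i(X,\omega/p^m)$. If $B=M_2(F)$, then $X$ is a Hilbert modular variety. We choose a toroidal compactification $X^\tor$ with boundary $D$, and put
\[
H^i_!=\mathrm{im}\bigl(H^i(X^\tor,\omega(-D)/p^m)\to H^i(X^\tor,\omega/p^m)\bigr).
\]
In this second case $H^0_!$ already consists of Katz modular forms, and $H^d_!$ is dual to it. So we will consider the degrees
\begin{equation}\label{eq:range}
0\le i\le d\ \text{ if } B\neq M_2(F),\qquad 0<i<d\ \text{ if } B=M_2(F).
\end{equation}
The ring $\T_S=\Z[T_v,\dia v^{\pm1}: v\notin S]$ acts on $H^i_!$. It includes the operators at the primes above $p$.

Classes in $H^i_!$ need not lift to characteristic zero. Hasse invariants make them congruent to forms of large weight \cite{ERX17a,Box15}. This attaches Galois representations to them, but forgets that the weight was one. Write $M_1(\nf,\Z/p^m)$ for the module of Katz Hilbert modular forms of parallel weight one on $\Gamma_1(\nf)$.

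\begin{problem}\label{prob}
Does the Hecke algebra act on $H^i_!$ through its action on $M_1(\nf,\Z/p^m)$, for some $\nf$ prime to $p$?
\end{problem}

For a division algebra, this asks for a Jacquet--Langlands transfer of torsion classes. For $B=M_2(F)$, it asks whether degree zero sees everything that occurs in the middle degrees. A weaker, Galois theoretic statement is needed in the method of Calegari and Geraghty \cite{CG18}. Emerton, Reduzzi and Xiao formulated it as follows \cite[Introduction]{ERX17b}.

\begin{conjecture}\label{conj}
Let $B=M_2(F)$, and let $\mf$ be a non-Eisenstein maximal ideal. Let $\mathcal I$ be the ideal of the unramified locus in the framed deformation ring at $p$. Then some power $\mathcal I^n$, with $n$ depending on $d$, kills the framed cohomology $H^\bullet(X^\tor,\omega/p^m)_\mf^{\square}$.
\end{conjecture}

We solve Problem \ref{prob} by proving that \eqref{eq:gen} stays modular on torsion classes.

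\begin{theorem}[Modularity]\label{thm:mod}
There is a finite set $S'\supset S$ of primes, none above $p$, with the following property. Let $m\ge1$, let $i$ be as in \eqref{eq:range}, and let $\lambda:\T_S\to\Z/p^m$ be an additive map that vanishes on the annihilator of $H^i_!$. Then there are an ideal $\nf$ supported on $S'$ and a form $f_\lambda\in M_1(\nf,\Z/p^m)$ whose $\af$-th Fourier coefficient is $\lambda(T_\af)$ if $\af$ is prime to $S'$, and $0$ otherwise.
\end{theorem}

\begin{theorem}[Transfer]\label{thm:transfer}
In the setting of Theorem \ref{thm:mod}, let $\T^i$ be the image of $\T_{S'}$ in $\End(H^i_!)$.
\begin{enumerate}
\item For some $\nf$ supported on $S'$, the ring $\T^i$ is a quotient of the image of $\T_{S'}$ in $\End(M_1(\nf,\Z/p^m))$. In particular, every homomorphism $\T^i\to\overline\F_p$ is the system of eigenvalues of a Katz Hilbert eigenform of weight one and level prime to $p$.
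\item If $p$ is odd, there is a two-dimensional pseudo-representation of $\mathrm{Gal}(\overline F/F)$ over $\T^i$ that is unramified at every $v\notin S'$, including those above $p$, and for which $\mathrm{Frob}_v$ has trace $T_v$ and determinant $\dia v$. For $p=2$ the same holds over $\T^i_\mf$ for every non-Eisenstein $\mf$.
\end{enumerate}
\end{theorem}

\begin{remark}
Let $B=M_2(F)$. The cohomology of the boundary is Eisenstein, so $H^i_!$ and $H^i(X^\tor,\omega/p^m)$ agree at a non-Eisenstein $\mf$. Hence part (2) gives Conjecture \ref{conj} for unramified $p$, with $n=1$, in the degrees $0<i<d$. At level $\Gamma_1$ the two remaining degrees are covered by \cite{DDW24} and Serre duality.
\end{remark}

\subsection{Comparison to Previous Works}
Katz forms of weight one in degree zero are usually studied by the doubling method, which rests on $q$-expansions. Over $\Q$ it was developed by Wiese \cite{Wie14}, Calegari--Geraghty \cite{CG18} and Calegari--Specter \cite{CS19}. For Hilbert modular forms, unramifiedness at $p$ is due to Dimitrov--Wiese \cite{DW20}, Emerton--Reduzzi--Xiao \cite{ERX17b} and Deo--Dimitrov--Wiese \cite{DDW24}. Kansal, Levin and Savitt have recently treated forms that have weight one at a single prime above $p$ \cite{KLS26}. We deduce part (2) of Theorem \ref{thm:transfer} from part (1) and \cite{DDW24}.

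Classes of positive degree, and classes on compact quaternionic varieties, have no $q$-expansions. The main theorem of \cite{ERX17b} reaches $H^1$ of a Hilbert modular surface by patching. It assumes that $p>3$ is inert, that the residual image contains $\SL_2(\F_p)$, and that Frobenius at $p$ has distinct eigenvalues. Our proofs of Theorem \ref{thm:mod} and Theorem \ref{thm:transfer}(1) use no Galois representations. For this reason they apply to all residual systems, the Eisenstein ones included, and they produce modular forms.

Integral operators $T_\pf$ for $\pf\mid p$ were constructed in \cite{ERX17b,FP23,Dia21}. We need the relations among all $T_{\pf^j}$, and we derive them in section \ref{subsec:hecke}.

\subsection{Proof Strategy}
Suppose for simplicity that $p$ is inert and that $F$ has narrow class number one. Put $y=\sum_n\lambda(T_n)q^n$. By the congruences to large weight, the part of $y$ with $p\nmid n$ is a $p$-adic modular form. The sequence $T_{p^j}$ is periodic, say of period $h$. Hence
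\begin{equation}\label{eq:AS}
y(q)-y(q^{p^h})\ \text{ is a $p$-adic modular form.}
\end{equation}
This is an equation of Artin--Schreier type. It would still hold if $T_p$ were replaced by any other element of the Hecke algebra, so it cannot imply that $y$ is modular.

The missing information comes from a larger Shimura variety. Up to a finite \'etale cover, $X\times X$ maps to a quaternionic Hilbert--Siegel variety $M$ of genus two. The special cycles on $M$ restrict to sums of Hecke correspondences, and their generating series restricts to $\theta y$, where $\theta$ is a unary theta series. Passing to a larger orthogonal group at the cost of a theta factor is the embedding trick of Borcherds \cite[section 8]{Bor98}, which Li has used over totally real fields \cite{Li23}. We do not show that $\theta y$ is modular. We only use that the cycle classes lie in a finite group, so that a Hecke operator at an auxiliary prime $\ell$ satisfies a monic equation on them. This gives a relation
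\begin{equation}\label{eq:rel}
\sum_C\theta_C\,y_C=0,
\end{equation}
where the $\theta_C$ are linearly independent theta series and the $y_C$ are built from twists of $y$.

By \eqref{eq:AS}, the $y_C$ are Frobenius invariant modulo $p$-adic modular forms. A standard argument from difference Galois theory (see \cite{vdPS97}) shows that every linear relation among invariant vectors comes from relations with constant coefficients. So \eqref{eq:rel} forces each $y_C$ to be a meromorphic $p$-adic modular form, and we recover $y$ from them. Finally, the space of all such $y$ is stable under $T_p=U+\dia pV$. The operator $V$ multiplies pole orders by $p$, and $U$ cannot compensate for this. Hence there are no poles. This way of playing $U$ against $V$ is classical for elliptic modular forms (see \cite{Gro90}).

\subsection{Outlook and Organization}
We do not optimize the level $\nf$, which involves auxiliary primes. We also do not describe the image of the transfer. Primes that ramify in $F$ are not treated, and our argument for removing poles would need a further idea there.

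Section \ref{sec:prelim} collects facts on Shimura varieties, Hecke operators and $p$-adic modular forms. Section \ref{sec:cycles} proves the recursion coming from special cycles. Section \ref{sec:mero} shows that the generating series is a meromorphic form of weight one. In section \ref{sec:proofs} we remove its poles and prove the two theorems.

\section{Preliminaries}\label{sec:prelim}
Let $\oo$ be the ring of integers of $F$, $\oo_p=\oo\otimes\Z_p$, and $P$ the set of primes above $p$. Let $\A$ be the ring of finite adeles of $F$ away from $p$, and $\Nm$ the absolute norm. Ideals called $\cf$ are fractional and prime to $p$.

\subsection{Quaternionic Shimura Varieties}\label{subsec:shimura}
Fix a maximal order $\Oc_B$ and a pure quaternion $\delta$ such that $b^*=\delta^{-1}\bar b\delta$ is a positive involution. We choose them so that $*$ becomes transposition under an isomorphism $\Oc_B\otimes\Z_p\cong M_2(\oo_p)$. Let $e_1$ be the first diagonal idempotent. The left $B$-module $B$ carries the alternating form $(u,v)=\Trd(\delta^{-1}u\bar v)$. We identify its endomorphism ring with $B$, letting $b$ act by $u\mapsto u\bar b$. Then $b$ scales the form by $\Nrd(b)$.

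Write the level away from $p$ as $K_S\times\prod_{v\notin S\cup P}\Oc_{B,v}^\times$, with $K_S\subset\prod_{v\in S}\Oc_{B,v}^\times$. The variety $X$ parametrizes triples $(A,\mu,\eta)$ of the following kind:
\begin{itemize}
\item $A$ is an abelian scheme of dimension $2d$ with an action of $\Oc_B$ that satisfies the determinant condition;
\item $\mu$ is a prime-to-$p$ quasi-polarization inducing $*$, taken up to totally positive scalars in $F$ that are units at $p$;
\item $\eta$ is a $K$-orbit of $\Oc_B$-linear trivializations of the prime-to-$p$ Tate module.
\end{itemize}
Each $\eta$ respects the pairings up to a multiplier $\epsilon(\mu,\eta)\in\A^\times(1)$. Put $E_K=F^\times\cap K$. We call $K$ \emph{sufficiently small} if all automorphisms of geometric points lie in $E_K$, if $-1\notin E_K$, and if $\Nm_{F/\Q}(E_K)=1$. Then $X$ is smooth of relative dimension $d$ over $\Z_p$. It is a finite \'etale quotient of a union of the moduli schemes of \cite{Kot92}; compare \cite[section 2]{ERX17b}.

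Let $\Hc=e_1H_1^{\mathrm{dR}}(A)$, with Hodge filtration $\Fc\subset\Hc$. Then $\omega=\det(\Hc/\Fc)^\vee$. The polarization identifies $\det\Fc$ with $\omega$. We divide this identification by the norm of the ideal of $\epsilon(\mu,\eta)$, which makes it independent of $\mu$. The Kodaira--Spencer map gives $\Omega^d_X\cong\omega^2$.

Serre duality gives a perfect pairing
\begin{equation}\label{eq:serre}
\langle\ ,\ \rangle:H^i_!\times H^{d-i}_!\to\Z/p^m.
\end{equation}
Let $X_0=X_{\F_p}$ if $B\ne M_2(F)$, and let $X_0$ be the non-ordinary locus of $X_{\F_p}$ otherwise. In both cases $X_0$ is proper. For $i$ as in \eqref{eq:range}, the map
\begin{equation}\label{eq:support}
H^i_{X_0}(X,\omega/p^m)\to H^i_!
\end{equation}
is surjective, and so is the one for $d-i$. Indeed, for $B=M_2(F)$ the higher direct images of $\omega^k(-D)$ on the minimal compactification vanish \cite{LS14}, and the ordinary locus of that compactification is affine.

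Enlarging $S$ does not weaken the theorems. So we assume that $S$ contains a prime $v_0\nmid 2$, and also the prime factors of an ideal $\nf_0$ for which $\Gamma_1(\nf_0)$ is sufficiently small.

\subsection{Hecke Operators as Cycle Classes}\label{subsec:hecke}
Let $M$ be smooth over $\Z_p$, and $\Nc$ a vector bundle of rank $d$ on it. Let $j:Z\to M$ be a finite unramified local complete intersection morphism, with an isomorphism between its normal bundle and $j^*\Nc$. Grothendieck duality \cite{Har66} gives a fundamental class
\[
[Z]\in H^d_{j(Z)}(M,\det\Nc^\vee).
\]
It is compatible with Tor-independent pullback and with finite \'etale pushforward.

For an ideal $\af\subset\oo$ prime to $S$, let $Z_\af\to X\times X$ be the scheme of $\Oc_B$-linear isogenies $u:A_1\to A_2$ of norm $\af$ that respect the level structures at $S$. The norm condition means that the $v$-primary part of $\ker u$ has order $\Nm(v)^{2\ord_v\af}$ for all $v$. This scheme is finite and unramified over $X\times X$, and proper over each factor.

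\begin{lemma}\label{lemma:flat}
The scheme $Z_\af$ is a flat local complete intersection of relative dimension $d$ over $\Z_p$. Its normal bundle is $\Hom_\oo(\Fc_1,\Hc_2/\Fc_2)$.
\end{lemma}
\begin{proof}
By Grothendieck--Messing theory, the obstruction to deforming $u$ lies in the stated bundle of rank $d$. So $Z_\af$ is locally cut out by $d$ equations, and it suffices to show that its special fibre has dimension at most $d$.

Let $b$ be an isogeny class with Newton point $\nu$, and let $\mu_h$ be the Hodge cocharacter. By \cite[Theorems 1.1 and 1.2]{Ham15}, the Newton stratum of $b$ and the reduced Rapoport--Zink space of $b$ have dimensions
\[
\langle\rho,\mu_h+\nu\rangle-\tfrac12\mathrm{def}(b)\quad\text{and}\quad\langle\rho,\mu_h-\nu\rangle-\tfrac12\mathrm{def}(b).
\]
Let $u_0$ be a point in the fibre of $Z_\af$ over a point $A_1$ of this stratum. Then $u\mapsto uu_0^{-1}$ maps that fibre quasi-finitely to the Rapoport--Zink space. Hence the part of $Z_\af$ above the stratum has dimension at most $\langle2\rho,\mu_h\rangle=d$.
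\end{proof}

We obtain classes $[Z_\af]\in H^d_{Z_\af}(X\times X,\omega\boxtimes\omega)$, and we define
\[
T_\af f=\tr_{\mathrm{pr}_1}\bigl([Z_\af]\cup\mathrm{pr}_2^*f\bigr).
\]
This makes sense on the cohomology of $\omega/p^m$ with supports in any isogeny-stable closed subset, and on the cohomology of its complement. It is compatible with the long exact sequences. Where $\af$ is invertible, taking the residue gives, for the appropriate sign convention, the usual formula
\[
(T_\af f)(A_1)=\Nm(\af)^{-1}\sum_u u^*f(A_2).
\]
The diamond operator $\dia v$ is the automorphism $\Nm(v)^{-1}u^*$ attached to $u:A\to A/A[v]$. It depends only on the class of $v$ in a ray class group whose modulus is supported on $S$ and the infinite places.

Composition of these operators is given by convolution of the classes (compare \cite{CR11}). Any such convolution is supported on a finite union $Z$ of images of schemes $Z_\af$. By Lemma \ref{lemma:flat} we have $H^{d-1}_Z((X\times X)_{\F_p},\omega\boxtimes\omega)=0$, so $H^d_Z(X\times X,\omega\boxtimes\omega)$ has no $p$-torsion. Thus identities between convolutions can be checked in characteristic zero. It follows that all these operators commute, and that
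\begin{equation}\label{eq:hecke}
T_\af T_\bff=T_{\af\bff}\ \text{ for coprime }\af,\bff,\qquad T_vT_{v^j}=T_{v^{j+1}}+\dia vT_{v^{j-1}}\ \text{ for }j\ge1,
\end{equation}
for all $v\notin S$, including $v\in P$. For the same reason $T_\pf$ agrees with the operator of \cite{ERX17b,Dia21} when $B=M_2(F)$.

From now on we fix $m$, and $i$ as in \eqref{eq:range}. Let $\Lambda$ be the finite group of maps $\lambda$ as in Theorem \ref{thm:mod}. It is a $\T_S$-module via $(\lambda T)(T')=\lambda(TT')$. Since \eqref{eq:serre} is perfect, each $\lambda$ is a sum of maps $T\mapsto\langle T\alpha,\beta\rangle$. By \eqref{eq:support} we can lift $\alpha$ and $\beta$ to classes with proper support. Then $\langle T_\af\alpha,\beta\rangle$ is, up to a fixed sign, the trace of $[Z_\af]\cup(\beta\boxtimes\alpha)$. This trace is defined even after the support of $[Z_\af]$ is forgotten. Hence there is a linear map
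\begin{equation}\label{eq:lift}
\tilde\lambda:H^d(X\times X,\omega\boxtimes\omega/p^m)\to\Z/p^m\quad\text{with}\quad\tilde\lambda([Z_\af])=\lambda(T_\af)\ \text{ for all }\af .
\end{equation}

By \eqref{eq:hecke}, the sequence $(T_{\pf^j})_{j\ge0}$ satisfies a reversible linear recursion in the finite ring $\End(H^i_!)$. So there is $h\ge1$ such that
\begin{equation}\label{eq:period}
T_{\pf^{j+h}}=T_{\pf^j}\ \text{ on }H^i_!\ \text{ for all }j\ge0\text{ and }\pf\in P.
\end{equation}

\subsection{Congruences to Large Weight}
The following is the main construction of \cite{ERX17a,Box15}. We recall the proof, since we need all Hecke operators of $B^\times$ and a congruence condition on the weight.

\begin{lemma}\label{lemma:high}
There is $k\ge3$ with $k\equiv1\bmod(p-1)p^m$ such that $H^i_!$ is a subquotient of $H^0(X,\omega^k)$, compatibly with the Hecke operators away from $S\cup P$.
\end{lemma}
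\begin{proof}
We construct Hecke-stable Cohen--Macaulay closed subschemes $W_j$ of $W_0=X_{\Z/p^m}$, supported on the Ekedahl--Oort strata of codimension at least $j$. Suppose $W_j$ is given. By \cite{Box15}, suitable powers of the generalized Hasse invariants glue and lift to a section $h_j$ of a positive power of $\omega$ on $W_j$, which vanishes exactly on the strata of codimension greater than $j$. It is built from the $p$-divisible group, so it is invariant under all prime-to-$p$ isogenies. It is not a zero divisor. We let $W_{j+1}$ be the zero scheme of a large power of $h_j$ with exponent divisible by $(p-1)p^m$.

For $j\ge1$ the scheme $W_j$ is projective and $\omega$ is ample on it. Put $k_0=1$. For $j<i$, Serre vanishing shows that $H^{i-j}(W_j,\omega^{k_j})$ is a quotient of $H^{i-j-1}(W_{j+1},\omega^{k_{j+1}})$, where $k_{j+1}-k_j$ is the weight of the chosen power of $h_j$. When $j=0$ and $B=M_2(F)$, we use here the sheaves $\omega^k(-D)$ on $X^\tor$ and the vanishing theorem of \cite{LS14}. Finally, a power of $h_i$ embeds $H^0(W_i,\omega^{k_i})$ into $H^0(W_i,\omega^k)$. For large $k$, the latter is a quotient of $H^0(X,\omega^k)$.
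\end{proof}

\subsection{$p$-adic Modular Forms}\label{subsec:padic}
Let $R=W(\overline\F_p)/p^m$. Let $\Qc$ be the ring of series $\sum a_tq^t$ over $R$, where $t$ is zero or totally positive and lies in $N^{-1}\oo$ for some $N$ prime to $p$. It is flat over $R$, and $\Qc/p$ is a domain. For $\pi\in F$ totally positive and integral at $p$, let $V_\pi$ be the endomorphism $q^t\mapsto q^{\pi t}$. A \emph{twist} of $\sum a_tq^t$ is a series $\sum g(t)a_tq^t$, with $g$ a locally constant function on $\A\times\oo_p$.

Consider the geometrically connected Hilbert modular varieties over $R$ of full level $N$ prime to $p$. Let $\Vc$ be the union over $N$ of the rings of functions on the Igusa towers over their ordinary loci. We use the following facts from \cite{Kat78,DR80}.
\begin{enumerate}
\item[(V1)] The ring $\Vc$ is flat over $R$. The $q$-expansion map $\Vc\to\Qc$ is injective, also modulo $p$. Each element of $\Vc$ is fixed by $V_\varepsilon$ for all $\varepsilon$ in a subgroup of finite index in $\oo^\times$.
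\item[(V2)] The group $\oo_p^\times$ acts on $\Vc$ with finite orbits. The sections of $\omega^k$ over the ordinary loci are the elements of weight $k$, that is, those on which $u$ acts by $\Nm(u)^k$.
\item[(V3)] The ring $\Vc$ contains the reduction of every classical form of parallel weight $k$ on $\Gamma(N)\cap\Gamma_1(p^j)$ with coefficients in $\Z_p$. For a form on $\Gamma(N)\cap\Gamma_0(p^j)$, the reduction has weight $k$.
\item[(V4)] Twists and the operators $V_\pi$ preserve $\Vc$. The $V_\pi$ commute with $\oo_p^\times$.
\end{enumerate}
Let $\Kc\subset\Qc'$ be the localizations of $\Vc\subset\Qc$ at the elements of $\Vc$ that are non-zero modulo $p$. Then $\Kc$ is free over $R$, and $\Kc/p$ is a field.

Twists preserve $\Kc\cap\Qc$. Indeed, a twist away from $p$ is a linear combination of ring automorphisms that preserve $\Vc$. For a twist at $p$, write an element as $a/b$ and replace $b$ by $b^{p^j}$. For large $j$ the exponents of $b^{p^j}$ are divisible by a large power of $p$, so the twist acts on the numerator only.

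\section{A Recursion from Special Cycles}\label{sec:cycles}
Fix $\ell\in\oo$ generating a prime ideal outside $S$, with
\begin{equation}\label{eq:ell}
\ell\equiv1\bmod 2pv_0,\qquad\ell\in K_S.
\end{equation}
Class field theory provides infinitely many such primes. Put
\[
\Omega=\bigl\{r\in F:\ r\in\tfrac12+\oo_p,\ \ r\in\oo_v\text{ for all }v\nmid p,\ \ r\equiv1\bmod v_0\bigr\}.
\]
This is a coset of a lattice. It satisfies $\ell\Omega\subset\Omega$ and $\Omega\cap-\Omega=\emptyset$.

Fix $\lambda\in\Lambda$, and an ideal $\cf$ prime to $S$ and $\ell$. Set $a(n)=\lambda(T_{n\cf})$ if $n\in\cf^{-1}$ is totally positive and lies in $\Nrd(K_S)$. Set $a(n)=0$ otherwise. Define
\[
\psi(t)=\sum_{r\in\Omega}a(t-r^2).
\]
We call $t\in F$ \emph{admissible} if it is totally positive and $4t\in\oo_p^\times$. The goal of this section is the following result.

\begin{proposition}\label{prop:rec}
There are $e\ge1$ and locally constant functions $g_j:\oo_\ell\to\Z/p^m$ for $-e\le j\le e$, with $g_e=1$, such that
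\[
\sum_{j=-e}^eg_j(t)\,\psi(\ell^{2j}t)=0
\]
for all admissible $t$ that are integral at $\ell$.
\end{proposition}

\subsection{The Cycles}
Choose $c\in\A^\times$ generating $\cf$, with $c_v=1$ for $v\in S\cup\{\ell\}$. Give $B_\A^2$ the form $c(\ ,\ )\oplus(\ ,\ )$. This is isometric to the standard form, because $c$ is a reduced norm. Let $G$ be the group of $B$-linear similitudes with multiplier in $\A^\times$. It acts by conjugation on the space $V$ of self-adjoint endomorphisms of trace zero. These are the matrices
\begin{equation}\label{eq:V}
x=\begin{pmatrix}r&c^{-1}\bar b\\ b&-r\end{pmatrix},\qquad r\in\A,\ b\in B_\A,\qquad x^2=Q(x)=r^2+c^{-1}\Nrd(b).
\end{equation}
Let $\varphi_0$ be the characteristic function of the set of $x\in V$ for which $r$ and $b$ are integral, $r\equiv1\bmod v_0$, and $b_S\in K_S$. Its component at $\ell$ is the characteristic function of a unimodular lattice $L$ of rank five.

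Let $\tilde K\subset G$ be the stabilizer of $\varphi_0$ and of the standard lattice in $B_\A^2$. It is compact and open, its component at $\ell$ is $\GSp_4(\oo_\ell)$, and it contains
\[
K'=\{(k_1,k_2)\in K\times K:\Nrd(k_1)=\Nrd(k_2)\}.
\]
Let $M$ be the moduli space of triples $(A,\mu,\eta)$ as in section \ref{subsec:shimura}, but with $A$ of dimension $4d$, and with $\eta$ a $\tilde K$-orbit of similitudes from $B_\A^2$. As before, we ignore scalar automorphisms. Then $M$ is a smooth Deligne--Mumford stack of relative dimension $3d$ over $\Z_p$. It is the quotient of a finite union of the schemes of \cite{Kot92} by a finite group. For $B=M_2(F)$ it is a Hilbert--Siegel variety.

Over $W(\overline\F_p)$, the bundle $\Hc=e_1H_1^{\mathrm{dR}}(A)$ is a sum of symplectic bundles $\Hc_\tau$ of rank four, indexed by the embeddings $\tau$ of $\oo$. Each contains a Lagrangian $\Fc_\tau$. Let
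\[
\Nc\subset\Hom_\oo(\Fc,\Hc/\Fc)
\]
be the subbundle of maps $\xi$ for which $\xi w$ is orthogonal to $w$ for all $w$. It has rank $d$. It is unchanged by scaling $\mu$ and by prime-to-$p$ quasi-isogenies. So Hecke operators away from $p$ act on the cohomology of $\Lc=\det\Nc^\vee$.

\begin{lemma}\label{lemma:finite}
The group $H^d(M,\Lc/p^m)$ is finite.
\end{lemma}
\begin{proof}
By d\'evissage and the Hochschild--Serre spectral sequence, it suffices to prove finiteness of $H^j$ for $j\le d$ on the special fibre of a PEL moduli scheme of neat level. This is smooth of dimension $3d$. It is open in its minimal compactification, which is projective with boundary of dimension at most $d$ \cite{Lan13}. By Grothendieck's finiteness theorem \cite[VIII, 2.3]{SGA2}, the cohomology of a vector bundle on it is finite in degrees at most $2d-2$. Since $d\ge2$, this includes the degree $d$.
\end{proof}

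Let $t$ be admissible, and let $\varphi$ be a $\tilde K$-invariant Schwartz function on $V$ with integer values. Following Kudla \cite{Kud97}, let $Z(t,\varphi)\to M$ parametrize the Rosati-invariant elements $x\in\End_B(A)\otimes\Q$ such that
\[
x^2=t,\qquad x+\tfrac12\text{ is integral at }p,\qquad\eta^{-1}x\eta\in\mathrm{supp}\,\varphi.
\]
It is finite and unramified over $M$.

\begin{lemma}\label{lemma:smooth}
The stack $Z(t,\varphi)$ is smooth of relative dimension $2d$ over $\Z_p$. The obstruction to deforming $x+\frac12$ identifies its normal bundle with $\Nc$.
\end{lemma}
\begin{proof}
The endomorphism $z=x+\frac12$ satisfies $z^2-z=t-\frac14$. The discriminant $4t$ of this equation is a unit at $p$. Hence $\Hc_\tau=\Hc_\tau^+\oplus\Hc_\tau^-$ is the orthogonal sum of two eigenspaces, whose eigenvalues differ by a unit. Both have rank two, because $x$ has trace zero. Accordingly $\Fc_\tau=\Fc_\tau^+\oplus\Fc_\tau^-$ is a sum of two lines.

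By Grothendieck--Messing theory, $z$ lifts along a square-zero thickening exactly when the lifted Lagrangians are again sums of lines in $\Hc_\tau^\pm$. This proves smoothness and gives the dimension. A tangent vector to $M$ is a family of symmetric $2\times2$ matrices $\xi_\tau:\Fc_\tau\to\Hc_\tau/\Fc_\tau$, and the obstruction is the commutator of $z$ and $\xi$. This is the alternating matrix whose off-diagonal entry is a unit times that of $\xi_\tau$.
\end{proof}

We write $[t,\varphi]\in H^d(M,\Lc/p^m)$ for the fundamental class of $Z(t,\varphi)$, where each component is weighted by $\varphi(\eta^{-1}x\eta)$.

\subsection{Restriction to the Product}
Let $X'$ parametrize pairs of triples $(A_j,\mu_j,\eta_j)$, $j=1,2$, as for $X$, with
\[
\epsilon(\mu_1,\eta_1)=c\,\epsilon(\mu_2,\eta_2).
\]
Here $(\mu_1,\mu_2)$ is taken up to a common scalar, and $(\eta_1,\eta_2)$ modulo $K'$. The forgetful map $\pi:X'\to X\times X$ is finite \'etale, and $A=A_1\times A_2$ defines a map $\iota:X'\to M$. Projection to the component $\Hom_\oo(\Fc_1,\Hc_2/\Fc_2)$ identifies $\iota^*\Nc$ with that bundle. Hence $\iota^*\Lc=\pi^*(\omega\boxtimes\omega)$.

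\begin{lemma}\label{lemma:restrict}
For admissible $t$ we have $\tilde\lambda(\pi_*\iota^*[t,\varphi_0])=\psi(t)$.
\end{lemma}
\begin{proof}
By \eqref{eq:V}, a point of $Z(t,\varphi_0)\times_MX'$ is a matrix
\[
x=\begin{pmatrix}r&u^\dagger\\ u&-r\end{pmatrix}
\]
with $r\in\Omega$. Here $u:A_1\to A_2$ is an isogeny that respects the level structures at $S$, and $u^\dagger u=n:=t-r^2$. We have $\Nrd(\eta_2^{-1}u\eta_1)=nc$. So $n$ is a totally positive element of $\cf^{-1}\cap\Nrd(K_S)$, and $u$ has norm $n\cf$.

Conversely, let such an $n$ and a point $u$ of $Z_{n\cf}$ be given. The equation $u^\dagger u=n$ determines $\mu_2$ from $\mu_1$. The ratio of the two multipliers then lies in $c\Nrd(K)$, which determines a $K'$-orbit of pairs $(\eta_1,\eta_2)$. An automorphism of a point of $X'$ is a pair of elements of $E_K$ with equal squares. Since $-1\notin E_K$, it is a scalar, and it fixes $u$.

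Hence the fibre product is the disjoint union over $r$ of the schemes $Z_{(t-r^2)\cf}$. By Lemma \ref{lemma:flat} it has the expected codimension $d$, so the fibre product is Tor-independent. The obstruction to deforming $x+\frac12$ projects to the obstruction to deforming $u$. Therefore $\pi_*\iota^*[t,\varphi_0]$ is the sum of the classes $[Z_{(t-r^2)\cf}]$, and we apply \eqref{eq:lift}.
\end{proof}

\subsection{The Hecke Action}
We now use a weak form of Eichler's commutation relation.

\begin{proof}[Proof of Proposition \ref{prop:rec}]
Let $T$ be the Hecke operator on $M$ attached to the element $\mathrm{diag}(\ell,\ell,1,1)$ of $\GSp_4(F_\ell)$. The cosets in its double coset move $L$ to its Kneser neighbours $L'$, each one once. The correspondence is finite \'etale, so
\[
T[t,\varphi_0]=\Bigl[t,\ \varphi_0^\ell\otimes\sum_{L'}1_{L'}\Bigr],
\]
where $\varphi_0^\ell$ is the part of $\varphi_0$ away from $\ell$.

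The neighbours correspond to the isotropic lines in $L/\ell L$. Let $x$ be a vector with $Q(x)\in\oo_\ell$. If $x\notin\ell^{-1}L$, it lies in no neighbour. If $x\in\ell^{-1}L\setminus L$, it lies in exactly one. If $x\in L\setminus\ell L$, it lies in those neighbours whose line is orthogonal to $x$. By Witt's theorem, their number depends only on $Q(x)\bmod\ell$. If $x\in\ell L$, it lies in all of them.

By \eqref{eq:ell}, the map $x\mapsto\ell x$ preserves $\varphi_0^\ell$ and the integrality condition at $p$. It multiplies the isomorphism of Lemma \ref{lemma:smooth} by $\ell$, so it changes fundamental classes by a unit. For admissible $t$ integral at $\ell$ we therefore get
\[
T[t,\varphi_0]=\alpha\,[\ell^2t,\varphi_0]+\beta(t)\,[t,\varphi_0]+\gamma\,[\ell^{-2}t,\varphi_0].
\]
Here $\alpha$ is a unit, $\gamma$ is a constant, and $\beta(t)$ depends only on $t\bmod\ell$. If $t$ is not integral at $\ell$, then $[t,\varphi_0]=0$.

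By induction, $T^e[t,\varphi_0]$ is the sum of $\alpha^e[\ell^{2e}t,\varphi_0]$ and of multiples of the $[\ell^{2j}t,\varphi_0]$ with $-e\le j<e$. The multipliers are locally constant functions of $t\in\oo_\ell$. By Lemma \ref{lemma:finite}, a monic polynomial in $T$ of some degree $e\ge1$ kills $H^d(M,\Lc/p^m)$. We apply it to $[t,\varphi_0]$, divide by $\alpha^e$, and use Lemma \ref{lemma:restrict}.
\end{proof}

\section{Meromorphy of the Generating Series}\label{sec:mero}
For $\lambda\in\Lambda$, a finite set $S'\supset S$ disjoint from $P$, and a subset $\Sigma\subset P$, define
\[
y^\Sigma_{S',\cf,\lambda}=\sum_n\lambda(T_{n\cf})\,q^n\in\Qc .
\]
The sum is over the totally positive $n\in\cf^{-1}$ for which $n\cf$ is prime to $S'$ and to $P\setminus\Sigma$. Let $\bff$ be an integral ideal supported on $P\setminus\Sigma$, and choose a totally positive $\pi$ whose ideal has $p$-part $\bff$. By \eqref{eq:hecke}, the part of $y^P_{S',\cf,\lambda}$ with $\ord_\qf n=\ord_\qf\bff$ for all $\qf\in P\setminus\Sigma$ equals
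\begin{equation}\label{eq:bounded}
V_\pi\,y^\Sigma_{S',\,\pi\bff^{-1}\cf,\,\lambda T_\bff}.
\end{equation}
In particular, scaling $\cf$ by a totally positive $p$-unit $w$ changes the series by $V_w^{-1}$.

\begin{lemma}\label{lemma:base}
The series $y^\emptyset_{S',\cf,\lambda}$ lies in $\Vc$ and has weight one.
\end{lemma}
\begin{proof}
By Lemma \ref{lemma:high}, the restriction of $\lambda$ to the operators away from $p$ factors through the Hecke algebra of $H^0(X,\omega^k)$. This algebra is reduced and free over $\Z_p$. By the classical Jacquet--Langlands correspondence, its characters are the systems of eigenvalues $\lambda_f$ of normalized Hilbert eigenforms $f$ of weight $k$ and level supported on $S$. So $\lambda$ lifts to a $\Z_p$-valued map $\sum_fc_f\lambda_f$ with $c_f\in\overline\Q_p$.

Our series is the reduction of the expansion at $\cf$ of $\sum_fc_ff^\flat$, where $f^\flat$ is obtained from $f$ by removing the coefficients that are not prime to $S'\cup P$. This form has level $\Gamma_0(p^2)$ at $p$. Now use (V3) and the congruence on $k$.
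\end{proof}

\subsection{A Linear Independence Lemma}
Let $\pi$ be a totally positive generator of a positive power of some $\pf\in P$, and put $\sigma=V_\pi$. It acts on $\Kc$ and on $\Qc'$.

\begin{lemma}\label{lemma:const}
The $\sigma$-invariants of $\Kc/p$ are $\overline\F_p$, and those of $\Kc$ are $R$.
\end{lemma}
\begin{proof}
The second claim follows from the first by flatness. For $\xi\in(F\otimes\mathbb R)_{\gg0}$ and a non-zero $a=\sum a_tq^t$ in $\Vc/p$, put
\[
o_\xi(a)=\min\{\tr(\xi t):a_t\ne0\}.
\]
This is a concave function of $\xi$, hence continuous. If $t\mapsto\tr(\xi t)$ is injective on $F$, then $o_\xi$ extends to a valuation of $\Kc/p$ with residue field $\overline\F_p$. By continuity, $o_\xi(a/b)=o_\xi(a)-o_\xi(b)$ is well defined for all $\xi$.

Let $g\in\Kc/p$ be non-zero. The function $o_\xi(g)/\Nm(\xi)^{1/d}$ is invariant under positive real scalars. By (V1) it is also invariant under a group of units of finite index. By Dirichlet's unit theorem it is bounded. If $\sigma g=g$, then $o_\xi(g)=o_{\pi^{-j}\xi}(g)$ for all $j$, and this tends to $0$ because $\Nm(\pi)>1$. So every non-zero invariant has $o_\xi=0$. Fix $\xi$ for which $o_\xi$ is a valuation as above, and subtract from $g$ its residue. The result is an invariant of positive valuation, so it is zero.
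\end{proof}

\begin{lemma}\label{lemma:disjoint}
Let $z_1,\dots,z_s\in\Qc'$ satisfy $\sigma z_j-z_j\in\Kc$. Let $b_1,\dots,b_s\in\Kc$ be linearly independent over $\overline\F_p$ modulo $p$. If $\sum_jb_jz_j\in\Kc$, then all $z_j$ lie in $\Kc$.
\end{lemma}
\begin{proof}
Let $N$ be the $R$-span of the $z_j$ in $\Qc'/\Kc$. We claim that $\Kc\otimes_RN\to\Qc'/\Kc$ is injective. This suffices, because the $b_j$ are part of an $R$-basis of $\Kc$.

A non-zero kernel would contain a non-zero element killed by $p$. By flatness, such an element lies in $(\Kc/p)\otimes_{\overline\F_p}N[p]$. So there would be a non-trivial relation $\sum_jc_jn_j=0$, with $c_j\in\Kc/p$ and with $n_j\in N[p]$ linearly independent over $\overline\F_p$. Take a shortest one, and scale it so that $c_1=1$. Since $\sigma$ fixes the $n_j$, the relation $\sum_j(\sigma c_j-c_j)n_j=0$ is shorter, hence trivial. By Lemma \ref{lemma:const} all $c_j$ lie in $\overline\F_p$. This is a contradiction.
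\end{proof}

\subsection{Restoring the Euler Factors above $p$}
\begin{proposition}\label{prop:mero}
There is a finite set $S'\supset S$, disjoint from $P$ and independent of $m$ and $i$, such that $y^P_{S',\cf,\lambda}\in\Kc$ for all $\cf$ and $\lambda$.
\end{proposition}
\begin{proof}
We prove by induction on $s$ that there is such a set $S_s$ with $y^\Sigma_{S_s,\cf,\lambda}\in\Kc$ whenever $|\Sigma|\le s$. The case $s=0$ is Lemma \ref{lemma:base}. For the inductive step, rename $S_{s-1}$ as $S$, choose $\ell$ as in \eqref{eq:ell}, and put $S_s=S\cup\{\ell\}$. By \eqref{eq:bounded} and the inductive hypothesis, we know the following.
\begin{itemize}
\item[$(*)$] A twist of $y^P_{S,\cf,\lambda}$ lies in $\Kc$ if the valuation of its exponents is unbounded at fewer than $s$ primes of $P$.
\end{itemize}
Let $|\Sigma|=s$. Assume that $\cf$ is prime to $S_s$, and use the notation of section \ref{sec:cycles}.

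\emph{Step 1: the relation.} Let $\chi(t)=1$ if $t\in\oo_\ell$, $4t\in\oo_p^\times$, and $t$ is a non-square in $F_\qf$ for all $\qf\in P\setminus\Sigma$. Let $\chi(t)=0$ otherwise. Multiply the identity of Proposition \ref{prop:rec} by $\chi(t)q^t$ and sum over $t$. We get
\[
\sum_{r\in\ell^{-e}\Omega}q^{r^2}z_r=0,\qquad
z_r=\sum_{\substack{-e\le j\le e\\ r\in\ell^{-j}\Omega}}\ \sum_n(\chi g_j)(r^2+n)\,a(\ell^{2j}n)\,q^n .
\]
The series $z_r$ depends only on the class $C$ of $r$ modulo a fixed lattice. So this is a finite relation
\begin{equation}\label{eq:thetarel}
\sum_C\theta_Cz_C=0,\qquad\theta_C=\sum_{r\in C}q^{r^2}.
\end{equation}
Since $\Omega\cap-\Omega=\emptyset$, the $\theta_C$ have disjoint supports and their non-zero coefficients are $1$.

Let $\theta$ be one of them. All their exponents lie in $\frac14+\oo_p$. Hence $\theta_C\theta^3$ is a classical form of weight two whose exponents are integral at $p$, and it has level $\Gamma(N)\cap\Gamma_1(p^j)$ for some $N$ and $j$. By (V3), the $\theta_C\theta^3$ lie in $\Vc$. They are linearly independent modulo $p$.

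\emph{Step 2: invariance.} Each $z_C$ is a sum of twists of $y^P_{S,\cf,\lambda}$, rescaled by powers of $\ell$. Its exponents have bounded valuation at each $\qf\in P\setminus\Sigma$. Indeed, if $4(r^2+n)$ is a unit and $n$ is small enough at $\qf$, then $r^2+n$ is a square in $F_\qf$.

Fix $\pf\in\Sigma$. Replace $h$ in \eqref{eq:period} by a multiple, so that $\pf^h$ has a totally positive generator $\pi$ that is close enough to $1$ at all primes of $S_s\cup P\setminus\{\pf\}$. The only condition that $\chi$ imposes at $\pf$ depends on $n\bmod\pf$. By \eqref{eq:period}, the coefficients of $z_C$ at $n$ and at $\pi n$ therefore agree whenever $\ord_\pf n\ge1$. So with $\sigma=V_\pi$,
\[
z_C-\sigma z_C=z_C|_{\ord_\pf n\le h}-\sigma\bigl(z_C|_{\ord_\pf n=0}\bigr).
\]
The right side lies in $\Kc$ by $(*)$. Multiply \eqref{eq:thetarel} by $\theta^3$ and apply Lemma \ref{lemma:disjoint}. It follows that every $z_r$ lies in $\Kc$.

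\emph{Step 3: extracting the series.} Let $r_0\in\Omega$ be a unit at $\ell$ and close to $\frac12$ at $p$. For $r=\ell^{-e}r_0$, only the term $j=e$ occurs in $z_r$. Applying $V_{\ell^{2e}}$, we see that $\sum a(n)q^n\in\Kc$ when the sum is restricted by the conditions
\[
n\equiv-r_0^2\bmod\ell^{2e},\qquad1+4n\in\oo_p^\times,\qquad1+4n\notin F_\qf^{\times2}\ \text{ for }\qf\in P\setminus\Sigma.
\]
For $\qf\in P\setminus\Sigma$, choose $n_\qf\in\oo/\qf$ such that $Y^2-Y-n_\qf$ is irreducible. Then $n_\qf\ne0$. Twist, and let $r_0$ run over the classes modulo $\ell^{2e}$ that are $1$ modulo $\ell$. We find that the part of $y^P_{S,\cf,\lambda}$ with
\begin{equation}\label{eq:coset}
n\in\Nrd(K_S),\qquad n\equiv-1\bmod\ell,\qquad n\equiv n_\qf\bmod\qf\ \text{ for }\qf\in P\setminus\Sigma,
\end{equation}
and with $n$ divisible by all primes of $\Sigma$, lies in $\Kc$. By $(*)$ we may drop this divisibility condition.

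The conditions \eqref{eq:coset} define a coset of an open subgroup of the compact group $\prod_v\oo_v^\times$, where $v$ runs over $S_s\cup P\setminus\Sigma$. This coset does not depend on $\cf$. Apply the result to $w\cf$, with $w$ totally positive and prime to $S_s\cup P$. By weak approximation, this gives the same statement for $\cf$ and every other coset. Summing over the finitely many cosets shows that $y^\Sigma_{S_s,\cf,\lambda}\in\Kc$. An arbitrary $\cf$ becomes prime to $S_s$ after scaling. Smaller sets $\Sigma$ are covered by $(*)$.
\end{proof}

\subsection{Weight, Level and Character}
Fix $S'$ as in Proposition \ref{prop:mero}. For $\nf$ divisible by $\nf_0$ and prime to $p$, let $Y=Y_1(\nf)$ be the Hilbert modular variety over $R$. Its components are indexed by the narrow ideal classes. A section of $\omega$ with coefficients $a(\af)$ has, apart from the constant term, the expansion $\sum_na(n\cf)q^n$ on the component of $\cf$.

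For $\pf\in P$, division by the $\pf$-part of the canonical subgroup gives a finite flat endomorphism $\Phi_\pf$ of the ordinary locus $Y^{\mathrm{ord}}$. We normalize it by a diamond operator, so that pullback along $\Phi_\pf$ is the operator $V_\pf$ that replaces $a(\af)$ by $a(\af/\pf)$. The operator $U_\pf$, which replaces $a(\af)$ by $a(\af\pf)$, is induced by an $\Oc$-linear map $\Phi_{\pf*}\omega\to\omega$. In weight one we have
\begin{equation}\label{eq:UV}
T_\pf=U_\pf+\dia\pf V_\pf
\end{equation}
over $Y^{\mathrm{ord}}$; see \cite{ERX17b,Dia22}. These operators also act on meromorphic sections, that is, on sections over dense open subsets.

\begin{proposition}\label{prop:level}
There is an ideal $\nf$ supported on $S'$ such that, for each $\lambda\in\Lambda$, the series $y^P_{S',\cf,\lambda}$ are the expansions of a meromorphic section $f_\lambda$ of $\omega$ on $Y_1(\nf)$. Moreover $Tf_\lambda=f_{\lambda T}$ for all $T\in\T_{S'}$.
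\end{proposition}
\begin{proof}
We may let $\cf$ run over finitely many ideals prime to $S'$. The finitely many elements $y=y^P_{S',\cf,\lambda}$ of $\Kc$ then have a common level $N$. Replace $h$ in \eqref{eq:period} by a multiple, so that each $\pf^h$ has a totally positive generator $\pi_\pf\equiv1\bmod N$. Put
\[
\Dc=\prod_{\pf\in P}(1-V_{\pi_\pf}).
\]
By \eqref{eq:period}, $\Dc y$ is the part of $y$ with $\ord_\pf n<h$ for all $\pf\in P$. By \eqref{eq:bounded} and Lemma \ref{lemma:base}, it lies in $\Vc$ and has weight one. The proof of that lemma shows that its level away from $p$ is supported on $S'$.

The kernel of $\Dc$ on $\Kc$ is $R$. Indeed, if $(1-V_{\pi_\pf})z\in R$, then $z$ is fixed by the $p^m$-th power of $V_{\pi_\pf}$, and Lemma \ref{lemma:const} gives $z\in R$. Let $E$ be the twist that keeps the exponents divisible by $v_0$. It is an average of unipotent elements at $v_0$, so it acts on $\Kc$. It fixes $R$ and kills $y$. Thus
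\begin{equation}\label{eq:inj}
\Dc\text{ is injective on }\ker E.
\end{equation}

The group $\oo_p^\times$ commutes with $\Dc$ and $E$. By \eqref{eq:inj}, $y$ has weight one. After multiplying a denominator of $y$ by its conjugates under $\oo_p^\times$, we see from (V2) that $y$ is a meromorphic section of $\omega$ at level $N$. The covering groups at the primes of $N$ outside $S'$ also commute with $\Dc$ and $E$, because $\pi_\pf\equiv1\bmod N$. So they fix $y$. Its expansion shows that $y$ is also fixed by the translations dual to $\cf^{-1}$ and by all totally positive units. Hence the series descend to a meromorphic section $f_\lambda$ on $Y_1(\nf)$, where $\nf$ is a high power of the product of the primes in $S'$.

Let $v\notin S'\cup P$. The classical lifts in the proof of Lemma \ref{lemma:base} show that $\dia v\Dc f_\lambda=\Dc f_{\lambda\dia v}$, since $\Nm(v)^{k-1}\equiv1\bmod p^m$. Diamond operators commute with $\Dc$ and $E$. So \eqref{eq:inj} gives $\dia vf_\lambda=f_{\lambda\dia v}$. Every ray class contains such a prime $v$, so this identity also holds for $v\in P$.

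For any $v\notin S'$, the $\af$-th coefficient of $T_vf_\lambda$ is now
\[
\lambda(T_{\af v})+\lambda(\dia vT_{\af/v})=\lambda(T_vT_\af)
\]
when $\af$ is prime to $S'$, and zero otherwise. Here we used \eqref{eq:hecke}, and \eqref{eq:UV} for $v\in P$. Hence $T_vf_\lambda=f_{\lambda T_v}$.
\end{proof}

\section{Proofs of Theorems}\label{sec:proofs}
It remains to remove the poles. This is where the weight one formula \eqref{eq:UV} is essential.

\begin{proposition}\label{prop:poles}
Let $\mathcal Y$ be a finite group of meromorphic sections of $\omega$ on $Y$ that is stable under $T_\pf$ and $\dia\pf$ for all $\pf\in P$. Then every element of $\mathcal Y$ is regular.
\end{proposition}
\begin{proof}
Write $\bar Y$ for the reduction of $Y$ modulo $p$. Since $Y$ is Cohen--Macaulay, a section is regular if it is regular at all points of codimension one.

\emph{Poles on the ordinary locus.} Consider the module of polar parts at the points of codimension one of $Y^{\mathrm{ord}}$. The operators $U_\pf$ and $V_\pf$ act on it, because $\Phi_\pf$ is finite and flat. Its $p$-torsion is the corresponding module for $\bar Y^{\mathrm{ord}}$.

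Suppose that $\mathcal Y$ has non-zero image in this module, and let $N$ be the $p$-torsion of the image. Then $N\ne0$. Let $\nu\ge1$ be the largest pole order that occurs in $N$. By \eqref{eq:UV} we have $V_\pf N\subset N+U_\pf N$. The operators $U_\pf$ and $V_\qf$ commute for $\pf\ne\qf$. Since $p$ is unramified, $V_p=\prod_\pf V_\pf$. Therefore
\[
V_pN\subset\sum_{\Sigma\subset P}\Bigl(\prod_{\pf\in\Sigma}U_\pf\Bigr)N.
\]
Modulo $p$, the operator $V_p$ is pullback by Frobenius. So the left side contains a pole of order $p\nu$. On the other hand, a reduced divisor $\Delta$ satisfies $\Delta\le\Phi_\pf^*(\Phi_\pf(\Delta)_{\mathrm{red}})$, and $U_\pf$ is linear over $\Phi_\pf^*$. So $U_\pf$ does not increase the largest pole order, and all poles on the right side have order at most $\nu$. This is a contradiction. Hence $\mathcal Y\subset H^0(Y^{\mathrm{ord}},\omega)$.

\emph{The operator $T_\pf$ near the non-ordinary locus.} Fix $\pf$, and write $\Phi=\Phi_\pf$. Let $H$ be the product of the partial Hasse invariants at the embeddings above $\pf$. It is a section of a line bundle $\mathcal A$ on $\bar Y$, and its divisor $C_\pf$ is reduced \cite{GO00}. The union $C$ of the $C_\pf$ is the non-ordinary locus. Modulo $p$, the map $\Phi$ extends to the partial Frobenius of $\bar Y$, which is finite, flat and bijective. It satisfies $\Phi^*\omega=\omega\otimes\mathcal A$ and $\Phi^*H=H^p$. We have
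\[
V_\pf f=\Phi^*f/H,\qquad U_\pf f=\tr_\Phi(f/H),
\]
as one checks on $q$-expansions. Here $\tr_\Phi:\Phi_*\Omega^d\to\Omega^d$ is the trace, and $\Omega^d=\omega^2$.

The special fibre of the correspondence $Z_\pf$ on $Y$ is reduced \cite{Pap95}. Where $H\ne0$, it consists of the two parts that give the two terms of \eqref{eq:UV}. So $H$ kills the class $[Z_\pf]\bmod p$ at the generic points of all other components. A class in $H^d$ with support of codimension $d$ on the smooth variety $\bar Y\times\bar Y$ is determined by its germs at the generic points of the support. We conclude that
\begin{equation}\label{eq:HT}
H\,T_\pf f=\dia\pf\Phi^*f+\tr_\Phi(H^{p-1}f)
\end{equation}
holds as an identity of classes on $\bar Y\times\bar Y$. It therefore holds for $f\in H^1_C(\bar Y,\omega)$.

\emph{Poles on the non-ordinary locus.} The map $H^0(Y^{\mathrm{ord}},\omega)\to H^1_C(Y,\omega)$ commutes with the $T_\pf$, and its kernel is $H^0(Y,\omega)$. The groups $H^0_C(Y,\omega/p^j)$ vanish. So the $p$-torsion of $H^1_C(Y,\omega)$ is $H^1_C(\bar Y,\omega)$, which is the module of polar parts along $C$.

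Suppose that $\mathcal Y$ has non-zero image, and let $N\ne0$ be the $p$-torsion of the image. Choose $\pf$ such that the largest pole order $\nu$ along $C_\pf$ in $N$ is positive, and choose $f\in N$ attaining it. We compare pole orders along $C_\pf$ in \eqref{eq:HT}. The left side has order at most $\nu-1$, because $T_\pf f\in N$. The last term has order at most $\nu$, by linearity over $\Phi^*$. But $\dia\pf\Phi^*f$ has a pole of order $p\nu>\nu$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mod}]
Take $S'$ from Proposition \ref{prop:mero}. By Proposition \ref{prop:level}, the sections $f_\lambda$ with $\lambda\in\Lambda$ form a finite group that is stable under $\T_{S'}$. By Proposition \ref{prop:poles} they are regular. Their Fourier coefficients lie in $\Z/p^m$. So they belong to $M_1(\nf,\Z/p^m)$ by the $q$-expansion principle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
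Let $\nf$ be as in Proposition \ref{prop:level}, and suppose that $T\in\T_{S'}$ kills $M_1(\nf,\Z/p^m)$. For every $\lambda\in\Lambda$ we have $f_{\lambda T}=Tf_\lambda=0$. The coefficient of this form at $\af=\oo$ is $\lambda(T)$. The maps $\lambda$ separate the points of the image of $\T_S$ in $\End(H^i_!)$. Hence $T$ kills $H^i_!$. This proves the first statement of (1). The second follows, because every maximal ideal of the Hecke algebra of $M_1(\nf,\Z/p^m)$ lies in the support of its $p$-torsion $M_1(\nf,\F_p)$.

For (2) we use the main theorem of \cite{DDW24} and its corollary. They attach a two-dimensional pseudo-representation to the Hecke algebra of Katz forms of weight one and level $\nf$ with $p$-power torsion coefficients. It is unramified at $v\nmid\nf p$, where Frobenius has trace $T_v$ and determinant $\dia v$. The same holds at $v\mid p$ if $p-1$ does not divide the ramification index of $v$, and it holds for all $v\mid p$ after localizing at a non-Eisenstein maximal ideal. In our case the ramification index is one. We push this pseudo-representation forward to $\T^i$ by (1).
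\end{proof}

\end{document}
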